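\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\Ex{\mathbf{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stationary nonlocal minimal surfaces]{Stationary nonlocal minimal surfaces: partial regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sets in $\R^{d+1}$ whose fractional perimeter of order $s\in(0,1/2)$ is stationary under compactly supported deformations. We assume neither minimality nor stability. We prove an $\eps$-regularity theorem of Allard type, and deduce that the boundary of such a set is a $C^\infty$ hypersurface away from a closed set of Hausdorff dimension at most $d-1$. This bound is attained. Moreover, stationary sets have locally finite classical perimeter and solve the nonlocal minimal surface equation in the viscosity sense. The main tool is an extension to arbitrary sets of the geometric error that Borthagaray, Li and Nochetto devised for finite element approximations of nonlocal minimal graphs.
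\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Interfaces in equilibrium are critical points of an energy, and they need not minimize it. Saddle points and limits of phase field models come only with the information that a first variation vanishes. A basic task is to turn this information into regularity.

Let us recall what happens for the area functional. By Allard's theorem \cite{Allard}, a stationary integral varifold is smooth wherever it is close to a plane of multiplicity one. The proof rests on the decay of the tilt excess, an $L^2$-distance between the tangent planes and a fixed plane. Because of the hypothesis on the multiplicity, the theorem gives regularity only on a dense open subset of the support.

The nonlocal counterpart of area is the $s$-perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}. For $s\in(0,1/2)$, an open set $\Omega\subset\R^{d+1}$ and a measurable set $E\subset\R^{d+1}$, it reads
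\begin{equation}\label{eq:Ps}
P_s(E,\Omega)=\frac12\iint_{Q_\Omega}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{d+1+2s}}\,dxdy,
\end{equation}
where $Q_\Omega$ consists of the pairs with at least one point in $\Omega$. The set $E$ is \emph{stationary} if the derivative of $P_s$ vanishes along the flow of every vector field with compact support in $\Omega$. Millot, Sire and Wang \cite{MSW} showed that such sets arise as limits of bounded energy solutions of the fractional Allen--Cahn equation. They also proved that the boundary of any stationary set has Minkowski dimension $d$, and that all its fractional perimeters are locally finite. These results do not produce a single regular point, nor do they bound the classical perimeter.

Our purpose is to settle both matters. We prove that, if $E$ is stationary in $\Omega$, then $\partial E\cap\Omega$ is a $C^\infty$ hypersurface outside a relatively closed set $\Sing(E)$, and
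\begin{equation}\label{eq:main}
\dim_{\cH}\Sing(E)\le d-1,\qquad \cH^d(\partial E\cap K)<\infty\quad\text{for every compact }K\subset\Omega .
\end{equation}
This holds for all $d\ge1$ and $s\in(0,1/2)$, and the dimension bound is sharp. We also prove that $\partial E$ is smooth at every point where it is touched by a ball.

The method comes from numerical analysis. For subgraphs, $P_s$ is a convex functional of the graph function \cite{Lombardini,BLN}. Borthagaray, Li and Nochetto \cite{BLN} measure the distance between two graphs by testing the difference of their first variations with the difference of the graphs. The outcome is a nonnegative \emph{geometric error}, which tends to a weighted $L^2$-distance between normals as $s\to1/2$. It can be estimated from the weak formulation alone, with no regularity of the solution. These are the properties required of a tilt excess. For a general set $E$ and a unit vector $\nu$, we use
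\begin{equation}\label{eq:es}
e_s^2(E,\nu;U)=\iint_{\{(x,y)\in U\times U\,:\,(x-y)\cdot\nu>0\}}\frac{\chi_E(x)\chi_{E^c}(y)}{|x-y|^{d+1+2s}}\,dxdy .
\end{equation}
For a subgraph, this is comparable to the squared error of \cite{BLN} with respect to a flat graph.

As in \cite{BLN}, we estimate $e_s$ by testing the equation with the difference between the two surfaces, which here is the field $(x\cdot\nu)\nu$. The difficulty is that a stationary set is not known to be a subgraph, or even to have a rectifiable boundary. Convexity is thus lost, and the resulting integrand changes sign. We show that it splits into $1-2s$ times the geometric error and a term governed by a positive definite kernel.

We next comment on earlier work. For minimizers, flatness implies $C^{1,\alpha}$ regularity \cite{CRS} and then smoothness \cite{BFV,FV}, and the singular set has dimension at most $d-2$ \cite{SV}. The proof in \cite{CRS} relies on the Euler--Lagrange equation in the viscosity sense. That equation is derived by adding mass to the set or removing mass from it, and stationarity gives no direct information on such competitors. Improvement of flatness is also known when the viscosity inequalities are assumed \cite{Moy}, and for nonlocal phase transitions \cite{DSV}. Density estimates for viscosity subsolutions are proved in \cite{KT}. The classical perimeter has been bounded under stability \cite{CSV} and under a bound on the Morse index \cite{CFS}. We are not aware of an earlier $\eps$-regularity theorem or perimeter bound under stationarity alone.

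Several ingredients below are borrowed. The scheme of excess decay by linearization is that of De Giorgi and Allard \cite{Allard,Simon}. The sign function in Lemmas \ref{lem:calibration} and \ref{lem:minimal} is the nonlocal calibration of Cabr\'e \cite{Cabre} and Pagliari \cite{Pagliari}. Monotonicity and compactness are taken from \cite{MSW}, and dimension reduction is due to Federer \cite{Federer}. The iterated covering in Theorem \ref{thm:area} is modelled on arguments for singular sets of elliptic equations \cite{HHL}.

The paper proceeds as follows. Section \ref{sec:formulation} defines stationary sets and recalls the energy of graphs. Section \ref{sec:error} develops the geometric error and proves a Caccioppoli inequality for it. Section \ref{sec:flat} contains the $\eps$-regularity result, Theorem \ref{thm:eps}. In Section \ref{sec:singular} we derive \eqref{eq:main} (Theorems \ref{thm:partial} and \ref{thm:area}) and the viscosity property (Theorem \ref{thm:visc}). Appendix \ref{app} states the results quoted from the literature.

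\section{Formulation of the problem}\label{sec:formulation}

We fix $d\ge1$ and $s\in(0,1/2)$, and abbreviate
\[
n=d+1,\qquad k(z)=|z|^{-n-2s}.
\]
Points of $\R^n$ are written $x=(x',x_n)$, and $e_n$ is the last coordinate vector. We denote balls of $\R^n$ by $B_r(x)$ and balls of $\R^d$ by $D_r(x')$, omitting the center when it is the origin. We set $Z_r=D_r\times(-r,r)$. The \emph{normal} of a half-space $\{x\cdot\nu<c\}$ is the unit vector $\nu$. Constants $C,c>0$ depend only on $d$ and $s$, unless we indicate otherwise.

Sets are identified up to Lebesgue null sets, and accordingly
\[
\partial E=\{x:\ 0<|E\cap B_r(x)|<|B_r|\ \text{ for all }r>0\}.
\]
Thus $\chi_E$ is constant on every connected open set that does not meet $\partial E$. Convergence of sets means convergence of their characteristic functions in $L^1_{\rm loc}(\R^n)$.

\subsection{Stationary sets}
Assume that $E$ has locally finite $s$-perimeter in $\Omega$, that is, $P_s(E,\Omega')<\infty$ for all $\Omega'\Subset\Omega$. Let $\Phi_t$ be the flow of $X\in C^1_c(\Omega';\R^n)$. A change of variables and dominated convergence give
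\begin{equation}\label{eq:variation}
\delta P_s(E)[X]:=\frac{d}{dt}\Big|_{t=0}P_s(\Phi_t(E),\Omega')=\iint_{E\times E^c}\cD X(x,y)\,k(x-y)\,dxdy,
\end{equation}
where
\[
\cD X(x,y)=\dv X(x)+\dv X(y)-(n+2s)\frac{(x-y)\cdot(X(x)-X(y))}{|x-y|^2}.
\]

\begin{Definition}[stationary sets and regular points]
A set $E$ of locally finite $s$-perimeter in $\Omega$ is stationary in $\Omega$ if $\delta P_s(E)[X]=0$ for all $X\in C^1_c(\Omega;\R^n)$. A point of $\partial E\cap\Omega$ is regular if, near it and after a rotation, $E$ is the subgraph of a $C^\infty$ function. The other points of $\partial E\cap\Omega$ form the relatively closed set $\Sing(E)$.
\end{Definition}

If $\partial E$ is smooth near $\supp X$, with outer normal $\nu_E$, then \eqref{eq:variation} takes the familiar form (see \cite[Section 6]{FFMMM})
\begin{equation}\label{eq:curvature}
\delta P_s(E)[X]=\int_{\partial E}\kappa_s[E]\,X\cdot\nu_E\,d\cH^d,\qquad
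\kappa_s[E](x)={\rm P.V.}\!\int(\chi_{E^c}-\chi_E)(y)\,k(x-y)\,dy .
\end{equation}
In particular, $\kappa_s[E]=0$ at the regular points of a stationary set.

We may modify a set far away at the price of a smooth forcing term.

\begin{Lemma}[change of exterior data]\label{lem:exterior}
Let $E$ be stationary in $Z_2$, let $A\cap Z_2=E\cap Z_2$, and put $f(x)=2\int(\chi_E-\chi_A)(y)k(x-y)\,dy$. Then
\begin{equation}\label{eq:f}
\|f\|_{C^1(Z_1)}\le C\int_{E\triangle A}(1+|y|)^{-n-2s}dy .
\end{equation}
If $E'$ and $A'$ are sets such that $w=\chi_{E'}-\chi_E=\chi_{A'}-\chi_A$ vanishes outside $Z_1$, then
\begin{equation}\label{eq:exterior}
P_s(E',Z_1)-P_s(E,Z_1)=P_s(A',Z_1)-P_s(A,Z_1)-\int fw .
\end{equation}
Moreover,
\begin{equation}\label{eq:forced}
\delta P_s(A)[X]=\int_A\dv(fX)\qquad\forall X\in C^1_c(Z_1;\R^n).
\end{equation}
\end{Lemma}
\begin{proof}
Estimate \eqref{eq:f} holds because $|x-y|\ge c(1+|y|)$ for $x\in Z_1$ and $y\notin Z_2$. Pairs in $Z_2\times Z_2$ contribute equally to both differences of perimeters in \eqref{eq:exterior}. Since $|a-b|=a+b-2ab$ for $a,b\in\{0,1\}$, a pair $x\in Z_1$, $y\notin Z_2$ contributes $w(x)(1-2\chi_E(y))k$ to the first and $w(x)(1-2\chi_A(y))k$ to the second. This proves \eqref{eq:exterior}. Taking $E'=\Phi_t(E)$, $A'=\Phi_t(A)$ and differentiating at $t=0$ gives \eqref{eq:forced}.
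\end{proof}

\subsection{The energy of a graph}
Following \cite{BLN}, we set
\[
G_s(t)=\int_0^t(1+r^2)^{-\frac{n+2s}2}dr,\qquad F_s(t)=\int_0^tG_s(r)\,dr,\qquad d_u(x',y')=\frac{u(x')-u(y')}{|x'-y'|}.
\]
The function $G_s$ is odd and bounded. If $A$ is the subgraph of $u\colon\R^d\to[-1,1]$, then by \cite[Proposition 2.3]{BLN} the quantities $P_s(A,Z_1)$ and
\[
I_s[u]=\iint_{Q_{D_1}}\frac{F_s(d_u(x',y'))}{|x'-y'|^{d-1+2s}}\,dx'dy'
\]
differ by a constant that does not depend on $u|_{D_1}$. The first variation of $I_s$ is
\begin{equation}\label{eq:a}
a(u;\zeta)=\iint_{\R^d\times\R^d}G_s(d_u(x',y'))\,\frac{\zeta(x')-\zeta(y')}{|x'-y'|^{d+2s}}\,dx'dy' .
\end{equation}
Because $G_s$ is bounded, $a(u;\cdot)$ is continuous on $W^{2s}_1(\R^d)$. Linearization at $u=0$ leads to
\[
\cL\zeta(x')={\rm P.V.}\!\int_{\R^d}\frac{\zeta(x')-\zeta(y')}{|x'-y'|^{d+1+2s}}\,dy',
\]
a positive multiple of $(-\Delta)^{s+1/2}\zeta$. On functions of $x\in\R^n$, we let $\cL$ act in the variable $x'$.

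\section{A geometric notion of error}\label{sec:error}

Given a set $E$ and a unit vector $\nu$, consider the measure on $\R^n\times\R^n$
\[
d\mu_{E,\nu}=\chi_E(x)\,\chi_{E^c}(y)\,\chi_{\{(x-y)\cdot\nu>0\}}\,k(x-y)\,dxdy .
\]
It charges the pairs in which a point of $E$ lies above a point of $E^c$, so it vanishes for half-spaces with normal $\nu$. The geometric error \eqref{eq:es} is $e_s^2(E,\nu;U)=\mu_{E,\nu}(U\times U)$.

\begin{Remark}[the case of graphs]
If $E$ is the subgraph of $u$, integration in the vertical variables gives
\[
e_s^2(E,e_n;D_r\times\R)=\frac12\iint_{D_r\times D_r}\frac{F_s(d_u(x',y'))}{|x'-y'|^{d-1+2s}}\,dx'dy' .
\]
The squared error $e_s^2(u,0)$ of \cite[Section 5]{BLN} has $d_uG_s(d_u)$ in place of $F_s(d_u)$. The two integrands are comparable, since $F_s(t)\le tG_s(t)\le2F_s(t)$.
\end{Remark}

\subsection{Basic properties}
The error controls the perimeter, and it changes little when $\nu$ is tilted.

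\begin{Lemma}[calibration]\label{lem:calibration}
Let $E$ have locally finite $s$-perimeter in $B_1$, let $\nu$ be a unit vector, and let $H'$ be a half-space with normal $\nu'$. Then
\begin{align}
P_s(E,B_{3/4})&\le2e_s^2(E,\nu;B_1)+C,\label{eq:cal1}\\
e_s^2(E,\nu';B_{3/4})&\le e_s^2(E,\nu;B_1)+C|\nu-\nu'|\,|(E\triangle H')\cap B_1|.\label{eq:cal2}
\end{align}
\end{Lemma}
\begin{proof}
Fix $\psi\in C^1_c(B_1)$ with $0\le\psi\le1$ and $\psi=1$ on $B_{7/8}$. Define
\[
\Gamma(E,\nu)=\int\psi(x)\psi(y)\,d\mu_{E,\nu},\qquad
b_\nu(x)=\psi(x)\int\sgn(z\cdot\nu)\,k(z)\big(\psi(x-z)-\psi(x)\big)dz .
\]
The radial function $k(z)\min\{1,|z|\}$ is integrable, and $\sgn(z\cdot\nu)\ne\sgn(z\cdot\nu')$ only on a cone of solid angle at most $C|\nu-\nu'|$. Hence $|b_\nu|\le C$ and $|b_\nu-b_{\nu'}|\le C|\nu-\nu'|$. We claim that
\begin{equation}\label{eq:cal}
2\Gamma(E,\nu)=\iint_{E\times E^c}\psi(x)\psi(y)k(x-y)\,dxdy+\int_Eb_\nu .
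\end{equation}
Write $2\chi_{\{z\cdot\nu>0\}}=1+\sgn(z\cdot\nu)$ and restrict the kernel to $|z|>\eps$. The term with the sign is antisymmetric in $(x,y)$, so its integral over $E\times E^c$ equals its integral over $E\times\R^n$. There we may replace $\psi(y)$ by $\psi(y)-\psi(x)$, because the kernel is odd. Letting $\eps\to0$ proves \eqref{eq:cal}.

Estimate \eqref{eq:cal1} follows, since the interaction of $B_{3/4}$ with $B_{7/8}^c$ is at most $C$. Identity \eqref{eq:cal} also gives $2\Gamma(E,\nu')-2\Gamma(E,\nu)=\int_E(b_{\nu'}-b_\nu)$. The same identity for $H'$ shows that $\int_{H'}(b_{\nu'}-b_\nu)=-2\Gamma(H',\nu)\le0$. Therefore
\[
2\Gamma(E,\nu')-2\Gamma(E,\nu)\le\int(\chi_E-\chi_{H'})(b_{\nu'}-b_\nu),
\]
which implies \eqref{eq:cal2}.
\end{proof}

For vertical fields, the first variation is the sum of a linear term and a term carried by $\mu_{A,e_n}$. This identity replaces the Lipschitz approximation of the classical theory.

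\begin{Lemma}[vertical variations]\label{lem:vertical}
Let $A$ have locally finite $s$-perimeter in $\Omega$, let $\phi\in C^\infty_c(\Omega)$, and let $H=\{x_n<0\}$. Then
\[
\frac12\,\delta P_s(A)[\phi e_n]=\int\cD(\phi e_n)\,d\mu_{A,e_n}+\int(\chi_A-\chi_H)\,\cL\phi\,dx .
\]
\end{Lemma}
\begin{proof}
Let $k_\eps(z)=(|z|^2+\eps^2)^{-(n+2s)/2}$ and
\[
S_\eps(x,y)=\partial_{x_n}\big(k_\eps(x-y)\phi(x)\big)+\partial_{y_n}\big(k_\eps(x-y)\phi(y)\big).
\]
This function is symmetric, it vanishes unless $x$ or $y$ lies in $\supp\phi$, and $|S_\eps|\le C_\phi k_\eps$. So it is integrable on $\R^n\times\R^n$. It converges pointwise to $k\,\cD(\phi e_n)$. By antisymmetry,
\begin{equation}\label{eq:Seps}
\iint_{A\times A^c}S_\eps=2\iint_{(A\times A^c)\cap\{x_n>y_n\}}S_\eps-\int_A\int_{\R^n}\sgn(x_n-y_n)S_\eps\,dydx .
\end{equation}
Integration in $y_n$ gives
\begin{align*}
\int\sgn(x_n-y_n)\,\partial_{x_n}\big(k_\eps(x-y)\phi(x)\big)dy&=-2\phi(x)\int_{\R^d}k_\eps(x'-y',0)\,dy',\\
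\int\sgn(x_n-y_n)\,\partial_{y_n}\big(k_\eps(x-y)\phi(y)\big)dy&=2\int_{\R^d}k_\eps(x'-y',0)\,\phi(y',x_n)\,dy' .
\end{align*}
Thus the inner integral in \eqref{eq:Seps} equals $-2\cL_\eps\phi(x)$, where $\cL_\eps$ is defined as $\cL$ but with kernel $k_\eps(\cdot,0)$. Using second differences, we see that $\cL_\eps\phi\to\cL\phi$ and $|\cL_\eps\phi|\le C_\phi(1+|x'|)^{-n-2s}$. Moreover, $\cL_\eps\phi$ vanishes for large $|x_n|$. Its integral over every horizontal hyperplane is zero, so $\int_H\cL_\eps\phi=0$. We conclude by dominated convergence in \eqref{eq:Seps}.
\end{proof}

\subsection{Estimates in a slab}\label{ss:slab}
In this subsection $H=\{x_n<0\}$, and we assume that
\begin{equation}\label{eq:slab}
E\text{ is stationary in }Z_2,\qquad (E\triangle H)\cap Z_2\subset\{|x_n|\le\delta\},\qquad 0<\delta\le\tfrac12 .
\end{equation}
We work with the error, the height and the tail,
\[
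\cG=e_s^2(E,e_n;Z_2),\qquad \cM=\int_{(E\triangle H)\cap Z_2}|x_n|\,dx,\qquad \cT=\int_{E\triangle H}(1+|x|)^{-n-2s}dx .
\]
Let $A=(E\cap Z_2)\cup(H\setminus Z_2)$, $w=\chi_A-\chi_H$ and $\mu=\mu_{A,e_n}$. By \eqref{eq:slab}, the measure $\mu$ is concentrated on pairs with $|x_n|,|y_n|\le\delta$. On each vertical line we record the moments
\[
u(x')=\int_\R w\,dx_n,\qquad m(x')=\int_\R x_nw\,dx_n=\int_\R|x_n||w|\,dx_n,\qquad v=m-\tfrac12u^2 .
\]
They vanish outside $D_2$, and $\int m=\cM$. For $t\in\R$, let $J(x',t)$ be the symmetric difference between $\{x_n:(x',x_n)\in A\}$ and $(-\infty,t)$. Then
\begin{equation}\label{eq:column}
\frac14|J(x',t)|^2\le\int_{J(x',t)}|x_n-t|\,dx_n=m-tu+\frac{t^2}2=v+\frac12(u-t)^2 .
\end{equation}
Indeed, the integral equals $\int(x_n-t)(\chi_A-\chi_{\{x_n<t\}})\,dx_n$, and among sets of given length it is smallest for an interval centered at $t$. Taking $t=u(x')$ shows that $v\ge0$; this function measures how far $A$ is from the subgraph of $u$. Taking $t=0$ shows that $\int|w|\le C\cM^{1/2}$.

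For almost every pair with $x_n>y_n$ we have
\[
\chi_A(x)\chi_{A^c}(y)=|w(x)|\chi_{\{y_n>0\}}+|w(y)|\chi_{\{x_n<0\}}-w(x)w(y).
\]
Let $N(x,y)$ be symmetric and integrable over $\{|x_n|,|y_n|\le\delta\}$, and let $I(t)$ be the interval between $0$ and $t$. It follows that
\begin{equation}\label{eq:star}
\int\frac Nk\,d\mu=\int|w(x)|\int_{\R^d\times I(x_n)}N(x,y)\,dydx-\frac12\iint w(x)w(y)N(x,y)\,dxdy .
\end{equation}
If $N$ depends only on $(x',y')$, this becomes
\begin{equation}\label{eq:star2}
\begin{aligned}
\int\frac Nk\,d\mu&=\iint N\Big(m(x')-\frac12u(x')u(y')\Big)dx'dy'\\
&=\iint N\Big(v(x')+\frac14|u(x')-u(y')|^2\Big)dx'dy' .
\end{aligned}
\end{equation}

\begin{Lemma}[Poincar\'e inequalities]\label{lem:poincare}
Assume \eqref{eq:slab}, and let $u_\rho(x')$ be the average of $u$ over $D_\rho(x')$. Then, for $\delta\le\rho\le1$,
\[
\cM\le C(\cG+\cT^2),\qquad \int v\le C\delta^{1+2s}\cG,\qquad \|u-u_\rho\|^2_{L^2(D_1)}\le C\rho^{1+2s}\cG .
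\]
\end{Lemma}
\begin{proof}
For any $\rho\ge\delta$, let $N$ be the characteristic function of $\{x',y'\in D_2,\ |x'-y'|<\rho\}$. On this set $|x-y|\le3\rho$ holds $\mu$-almost everywhere. Hence the left side of \eqref{eq:star2} is at most $C\rho^{n+2s}\cG$. With $\rho=4$, the first line of \eqref{eq:star2} gives $|D_2|\cM\le C\cG+\frac12(\int u)^2$, and $|\int u|\le C\cT$. With $\rho=\delta$, the second line gives $\delta^d\int v\le C\delta^{n+2s}\cG$. The last estimate follows from the second line and Jensen's inequality.
\end{proof}

We now use stationarity. Let $f$ be as in Lemma \ref{lem:exterior}, so that $\|f\|_{C^1(Z_1)}\le C\cT$. By \eqref{eq:forced} and Lemma \ref{lem:vertical}, every $\phi\in C_c^\infty(Z_1)$ satisfies
\begin{equation}\label{eq:weak}
2\int\cD(\phi e_n)\,d\mu+2\int w\,\cL\phi=\int_{\R^d}(f\phi)(x',0)\,dx'+\int w\,\partial_n(f\phi).
\end{equation}
The first integrand vanishes outside $\Sigma=\{(x,y):x'\in D_1\text{ or }y'\in D_1\}$, and
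\begin{equation}\label{eq:Sigma}
\mu(\Sigma)\le\cG+C\cM .
\end{equation}
To see this, note that the pairs of $\Sigma$ with $x',y'\in D_2$ contribute at most $\cG$. For the remaining pairs, apply the first line of \eqref{eq:star2} with $N=|x'-y'|^{-n-2s}\ge k$ on them and $N=0$ elsewhere.

We fix a cutoff $\beta\in C^\infty_c(-1,1)$ with $\beta=1$ on $[-3/4,3/4]$.

\begin{Lemma}[linearized equation]\label{lem:linear}
Assume \eqref{eq:slab}. For every $\zeta\in C^\infty_c(D_1)$,
\[
\Big|\int u\,\cL\zeta\Big|\le C\cT\|\zeta\|_{L^1}+C(\cG+\cM)\|\nabla\zeta\|_{L^\infty}.
\]
\end{Lemma}
\begin{proof}
Take $\phi=\zeta(x')\beta(x_n)$ in \eqref{eq:weak}. Then $\int w\,\cL\phi=\int u\,\cL\zeta$, and the right side is bounded by $C\cT\|\zeta\|_{L^1}$. In the slab we have $|\cD(\phi e_n)|\le C\|\nabla\zeta\|_{L^\infty}\chi_\Sigma$, so \eqref{eq:Sigma} applies.
\end{proof}

The next estimate is the core of the paper.

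\begin{Theorem}[Caccioppoli inequality]\label{thm:cacc}
Assume \eqref{eq:slab}. Then
\[
e_s^2(E,e_n;Z_{1/2})\le C\big(\cM+\cT^2+\delta\,\cG\big).
\]
\end{Theorem}
\begin{proof}
Fix $\eta\in C^\infty_c(D_1)$ with $0\le\eta\le1$ and $\eta=1$ on $D_{1/2}$. Take $\phi=\eta^2(x')\,x_n\,\beta(x_n)$ in \eqref{eq:weak}. We have
\[
\phi(x',0)=0,\qquad \Big|\int w\,\cL\phi\Big|=\Big|\int m\,\cL(\eta^2)\Big|\le C\cM,\qquad\Big|\int w\,\partial_n(f\phi)\Big|\le C\cT\cM^{1/2}.
\]
Consequently,
\begin{equation}\label{eq:upper}
\int\cD(\phi e_n)\,d\mu\le C(\cM+\cT^2).
\end{equation}

Write $z=x-y$, $\eta_x=\eta(x')$ and $\eta_y=\eta(y')$. In the slab, $\partial_n\phi(x)+\partial_n\phi(y)=\eta_x^2+\eta_y^2\ge2\eta_x\eta_y$ and
\[
\phi(x)-\phi(y)=\eta_x\eta_yz_n+(\eta_x-\eta_y)(\eta_xx_n+\eta_yy_n).
\]
The last product is bounded by $C\delta|z|\chi_\Sigma$. Hence, $\mu$-almost everywhere,
\begin{equation}\label{eq:split}
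\cD(\phi e_n)\ge(1-2s)\eta_x\eta_y+\eta_x\eta_y\,q(z)-C\delta\chi_\Sigma,\qquad q(z)=1+2s-(n+2s)\frac{z_n^2}{|z|^2}.
\end{equation}
The function $q$ changes sign. Nevertheless, we claim that
\begin{equation}\label{eq:claim}
\int\eta_x\eta_y\,q(x-y)\,d\mu\ge-C\cM .
\end{equation}

Let $\Delta'$ be the Laplacian in the first $d$ variables, and set
\[
\Psi_\eps(z)=\frac{(|z|^2+\eps^2)^{-(n+2s-2)/2}}{n+2s-2}.
\]
Then $\nabla\Psi_\eps=-zk_\eps$, and so
\[
\Delta'\Psi_\eps=k_\eps\Big((n+2s)\frac{|z'|^2}{|z|^2+\eps^2}-d\Big).
\]
Thus $|\Delta'\Psi_\eps|\le Ck$ and $\Delta'\Psi_\eps\to kq$ pointwise as $\eps\to0$. We apply \eqref{eq:star} with $N=\eta_x\eta_y\Delta'\Psi_\eps(x-y)$.

Since $n+2s>2$, the function $\Psi_\eps$ is a positive superposition of Gaussians. Therefore $\Psi_\eps$ and $-\Delta'\Psi_\eps$ have nonnegative Fourier transforms, and the second term in \eqref{eq:star} has a favorable sign:
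\[
-\frac12\iint(\eta w)(x)\,(\eta w)(y)\,\Delta'\Psi_\eps(x-y)\,dxdy\ge0 .
\]
In the first term we integrate by parts in $y'$. Because $2s<1$,
\[
\Big|\int_{\R^d}\eta(y')\Delta'\Psi_\eps(x-y)\,dy'\Big|=\Big|\int_{\R^d}\Delta\eta(y')\,\Psi_\eps(x-y)\,dy'\Big|\le C\int_{D_1}|x'-y'|^{1-2s-d}dy'\le C .
\]
So the first term is at least $-C\int|w||x_n|=-C\cM$. Letting $\eps\to0$ proves \eqref{eq:claim}; dominated convergence applies because $P_s(A,Z_1)<\infty$.

Combining \eqref{eq:Sigma}--\eqref{eq:claim}, we obtain $(1-2s)\int\eta_x\eta_y\,d\mu\le C(\cM+\cT^2+\delta\cG)$, and the theorem follows.
\end{proof}

\section{Regularity at flat points}\label{sec:flat}

For a half-space $H$ with normal $\nu$, we define the scale invariant tail and excess
\begin{align*}
T(E,H;p,r)&=r^{2s}\int_{E\triangle H}(r+|x-p|)^{-n-2s}dx,\\
\Ex(E,H;p,r)&=r^{2s-n}e_s^2(E,\nu;B_r(p))+T(E,H;p,r)^2 .
\end{align*}
We do not require $p\in\partial H$.

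\subsection{Decay of the excess}
We first check that a small excess places us in the setting of \S\ref{ss:slab}.

\begin{Lemma}[confinement]\label{lem:confine}
For every $\delta\in(0,1/4)$ there is $\eps(\delta)>0$ with the following property. Let $E$ be stationary in $B_r(p)$, with $p\in\partial E$ and $\Ex(E,H;p,r)\le\eps(\delta)$. Then, inside $B_{r/2}(p)$, both $\partial E$ and $E\triangle H$ lie within distance $\delta r$ of $\partial H$.
\end{Lemma}
\begin{proof}
We may take $p=0$ and $r=1$. Consider sets $E_j$ as in the statement and $H_j=\{x_n<c_j\}$ with $\Ex(E_j,H_j;0,1)\to0$. It suffices to prove the conclusion along a subsequence, so assume $c_j\to c_\infty\in[-\infty,\infty]$. The tails tend to zero, whence $E_j\to H_\infty=\{x_n<c_\infty\}$.

By \eqref{eq:cal1}, the perimeters $P_s(E_j,B_{3/4})$ are bounded. By Proposition \ref{prop:MSW}(b), all limits in $B_{3/4}$ of points of $\partial E_j$ belong to $\partial H_\infty$. Since $0\in\partial E_j$, we get $c_\infty=0$. We also get $\partial E_j\cap B_{1/2}\subset\{|x_n-c_j|\le\delta\}$ for large $j$. On each of the two remaining parts of $B_{1/2}$ the function $\chi_{E_j}$ is constant. By $L^1$ convergence, it equals $\chi_{H_j}$ there for large $j$.
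\end{proof}

\begin{Proposition}[excess decay]\label{prop:decay}
There exist $\theta\in(0,1)$ and $\eps_1,C_1>0$, depending only on $d$ and $s$, with the following property. Let $E$ be stationary in $B_r(p)$, with $p\in\partial E$ and $\Ex(E,H;p,r)\le\eps_1$. Then there is a half-space $H'$ such that
\[
\Ex(E,H';p,\theta r)\le\tfrac14\Ex(E,H;p,r),\qquad|\nu'-\nu|^2\le C_1\Ex(E,H;p,r),
\]
where $\nu$ and $\nu'$ are the normals of $H$ and $H'$.
\end{Proposition}
\begin{proof}
If the excess vanishes, then $E=H$ and we take $H'=H$. Otherwise, we normalize $r=8$ and $H=\{x_n<0\}$, with $p$ on the vertical axis. Consider any sequence $(E_j,p_j)$ of this kind with
\[
0<\sigma_j^2:=\Ex(E_j,H;p_j,8)\to0 .
\]
We show that the conclusion holds along a subsequence, with $\theta$ and $C_1$ independent of the sequence. The existence of $\eps_1$ then follows by contradiction.

\emph{Step 1: linearization.} By Lemma \ref{lem:confine}, $p_j\to0$ and \eqref{eq:slab} holds with $\delta=\delta_j\to0$. We use the notation of \S\ref{ss:slab} with an index $j$. The definition of the excess and Lemma \ref{lem:poincare} give
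\begin{equation}\label{eq:bounds}
\cG_j+\cT_j^2+\cM_j\le C\sigma_j^2,\qquad\int v_j=o(\sigma_j^2).
\end{equation}
Since $u_j^2\le2m_j$, a subsequence of $U_j=u_j/\sigma_j$ converges weakly in $L^2(\R^d)$ to some $U$. This limit vanishes outside $D_2$, and $\|U\|_{L^2}\le C$.

For fixed $\rho\in(0,1)$, the averages $(U_j)_\rho$ converge to $U_\rho$ in $L^2(D_1)$. By Lemma \ref{lem:poincare}, $\|U_j-(U_j)_\rho\|_{L^2(D_1)}^2\le C\rho^{1+2s}$ as soon as $\delta_j\le\rho$. Hence $U_j\to U$ strongly in $L^2(D_1)$.

Dividing the estimate of Lemma \ref{lem:linear} by $\sigma_j$, we find $|\int U\cL\zeta|\le C\|\zeta\|_{L^1}$ for all $\zeta\in C_c^\infty(D_1)$. By Proposition \ref{prop:linear}, there is an affine function $\ell$ with
\begin{equation}\label{eq:taylor}
|\ell(0)|+|\nabla\ell|\le C,\qquad|U(x')-\ell(x')|\le C|x'|^{1+s}\quad\text{in }D_{1/2}.
\end{equation}
Let $H_j'=\{x_n<\sigma_j\ell(x')\}$. Its normal satisfies $|\nu_j'-e_n|\le C\sigma_j$, which determines $C_1$. Put $m_j'=v_j+\frac12(u_j-\sigma_j\ell)^2$, so that
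\begin{equation}\label{eq:mprime}
\sigma_j^{-2}m_j'\to\tfrac12(U-\ell)^2\quad\text{in }L^1(D_1).
\end{equation}

\emph{Step 2: the tail.} Let $\lambda\in(0,1/8]$, and let $q_j\to0$ be any points on the vertical axis. By \eqref{eq:column}, the vertical sections of $(E_j\triangle H_j')\cap Z_{1/2}$ have length at most $2(m_j')^{1/2}$. Outside $Z_{1/2}$, we use $E_j\triangle H_j'\subset(E_j\triangle H)\cup(H\triangle H_j')$. For large $j$ this gives
\[
T(E_j,H_j';q_j,\lambda)\le2\lambda^{2s}\int_{D_{1/2}}\frac{(m_j')^{1/2}\,dx'}{(\lambda+|x'|)^{n+2s}}+C\lambda^{2s}\Big(\cT_j+\int_{\R^d}\frac{\sigma_j|\ell(x')|\,dx'}{(1+|x'|)^{n+2s}}\Big).
\]
From \eqref{eq:bounds}--\eqref{eq:mprime} we deduce
\begin{equation}\label{eq:tail}
\limsup_{j\to\infty}\frac{T(E_j,H_j';q_j,\lambda)}{\sigma_j}\le C\lambda^{2s}\int_{\R^d}\frac{|x'|^{1+s}dx'}{(\lambda+|x'|)^{n+2s}}+C\lambda^{2s}\le C\lambda^s .
\end{equation}

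\emph{Step 3: the geometric error.} Now take $q_j=(0,\sigma_j\ell(0))\in\partial H_j'$. Let $\widehat E_j$ be the set $(E_j-q_j)/\lambda$, rotated so that $\nu_j'$ becomes $e_n$. The cylinder $Z_2$ in the new coordinates corresponds to a subset of $B_{3\lambda}(q_j)$, which lies in $B_{4\lambda}\subset B_{1/2}$ for large $j$. Thus $\widehat E_j$ satisfies \eqref{eq:slab} with $\widehat\delta_j=(\delta_j+C\sigma_j)/\lambda\to0$.

Its tail $\widehat\cT_j$ is bounded by \eqref{eq:tail}. By \eqref{eq:cal2}, its error satisfies $\widehat\cG_j\le C\lambda^{2s-n}\sigma_j^2$, so $\widehat\delta_j\widehat\cG_j=o(\sigma_j^2)$. The distance to $\partial H_j'$ is at most the vertical distance, so \eqref{eq:column}, \eqref{eq:taylor} and \eqref{eq:mprime} yield
\[
\limsup_{j\to\infty}\frac{\widehat\cM_j}{\sigma_j^2}\le\lim_{j\to\infty}\frac{\lambda^{-n-1}}{\sigma_j^2}\int_{D_{4\lambda}}m_j'\le C\lambda^{2s}.
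\]
Theorem \ref{thm:cacc} for $\widehat E_j$ now gives
\[
\limsup_{j\to\infty}\sigma_j^{-2}\lambda^{2s-n}e_s^2\big(E_j,\nu_j';B_{\lambda/2}(q_j)\big)\le C\lambda^{2s}.
\]
For large $j$ we have $B_{\lambda/4}(p_j)\subset B_{\lambda/2}(q_j)$. Using also \eqref{eq:tail} with center $p_j$ and radius $\lambda/4$, we arrive at
\[
\limsup_{j\to\infty}\sigma_j^{-2}\,\Ex(E_j,H_j';p_j,\lambda/4)\le C\lambda^{2s}.
\]
Here $C$ depends only on $d$ and $s$. We choose $\lambda$ with $C\lambda^{2s}\le1/8$ and set $\theta=\lambda/32$.
\end{proof}

\subsection{Smoothness}
Iterating Proposition \ref{prop:decay} will produce a Lipschitz graph. To reach the known theory for minimizers, we use the geometric error once more, now relative to that graph.

\begin{Lemma}[stationary graphs are locally minimizing]\label{lem:minimal}
Let $E$ be stationary in $Z_2$. Assume that $E\cap Z_2=\{x\in Z_2:x_n<u(x')\}$, where $u$ is $\frac14$-Lipschitz and $u(0)=0$. Then there is $\rho=\rho(d,s)>0$ such that $P_s(E,B_\rho)\le P_s(E',B_\rho)$ whenever $E'\triangle E\subset B_\rho$.
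\end{Lemma}
\begin{proof}
Extend $u$ to a $\frac14$-Lipschitz function on $\R^d$ with $|u|\le1/2$. Let $A$ be its subgraph and $f$ be as in Lemma \ref{lem:exterior}, so $\|f\|_{C^1(Z_1)}\le C$. For $\zeta\in C_c^\infty(D_1)$ and small $t$, the flow of $\zeta(x')\beta(x_n)e_n$ takes $A$ to the subgraph of $u+t\zeta$. Hence \eqref{eq:forced} and \eqref{eq:a} give
\begin{equation}\label{eq:graph-weak}
a(u;\zeta)=\int f(x',u(x'))\,\zeta(x')\,dx' .
\end{equation}
By mollification, this holds for all $\zeta\in W^{2s}_1(\R^d)$ with compact support in $D_1$.

Let $\rho<1/2$ and $E'\triangle E\subset B_\rho$, with $P_s(E',B_\rho)<\infty$. Then $w=\chi_{E'}-\chi_E$ belongs to $W^{2s}_1(\R^n)$. Define
\[
\chi_{A'}=\chi_A+w,\qquad \omega(x')=\int_\R w\,dx_n,\qquad\tau(x)=x_n-u(x').
\]
For $x'\ne y'$ we have $\iint(w(x)-w(y))k\,dx_ndy_n=c\,(\omega(x')-\omega(y'))|x'-y'|^{-d-2s}$. Therefore $\omega\in W^{2s}_1(\R^d)$, and $\omega$ is admissible in \eqref{eq:graph-weak}.

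Let $\varsigma=\sgn(\tau(x)-\tau(y))$. Almost everywhere, the expression
\[
|\chi_{A'}(x)-\chi_{A'}(y)|+\varsigma\,(\chi_{A'}(x)-\chi_{A'}(y))
\]
equals $2$ if the point with larger $\tau$ lies in $A'$ and the other does not, and it equals $0$ otherwise. The same expression for $A$ vanishes. Subtracting the two and integrating against $k/2$, we obtain
\[
P_s(A',Z_1)-P_s(A,Z_1)=2\Gamma-\frac12\iint\varsigma\,(w(x)-w(y))\,k,\qquad\Gamma=\iint_{(A'\times A'^c)\cap\{\tau(x)>\tau(y)\}}k .
\]
For $x'\ne y'$, both $\int\varsigma k\,dx_n$ and $\int\varsigma k\,dy_n$ equal $-2G_s(d_u)|x'-y'|^{-d-2s}$. So the right side above is $2\Gamma+a(u;\omega)$. By \eqref{eq:exterior} and \eqref{eq:graph-weak},
\begin{equation}\label{eq:gain}
P_s(E',B_\rho)-P_s(E,B_\rho)=2\Gamma+\int\big(f(x',u(x'))-f(x)\big)w(x)\,dx\ge2\Gamma-C\int|w||\tau| .
\end{equation}

Suppose $w(x)=1$. The points $y$ with $\rho<|y'|<2\rho$ and $0<\tau(y)<\tau(x)$ lie outside $A'$ and within distance $5\rho$ of $x$. They fill a set of measure $c\rho^d\tau(x)$. The case $w=-1$ is symmetric. Hence $\Gamma\ge c\rho^{-1-2s}\int|w||\tau|$, and \eqref{eq:gain} is nonnegative when $\rho$ is small.
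\end{proof}

\begin{Theorem}[$\eps$-regularity]\label{thm:eps}
There is $\eps_0=\eps_0(d,s)>0$ with the following property. Let $E$ be stationary in $B_r$, with $0\in\partial E$. Assume that $\Ex(E,H;0,r)\le\eps_0$ for a half-space $H$ with normal $e_n$. Then
\[
E\cap Z_{r/16}=\{x\in Z_{r/16}:x_n<u(x')\}
\]
for some $u\in C^\infty(D_{r/16})$ with $u(0)=0$ and $|\nabla u|\le1/4$.
\end{Theorem}
\begin{proof}
Let $r=1$, $r_i=\theta^i/2$ and $\delta=\theta/100$. For every $p\in\partial E\cap B_{1/2}$ we have $\Ex(E,H;p,r_0)\le C\eps_0$. If $\eps_0$ is small, Proposition \ref{prop:decay} can be iterated. It produces half-spaces $H_i$, with normals $\nu_i$, such that
\[
\Ex(E,H_i;p,r_i)\le C4^{-i}\eps_0\le\eps(\delta),\qquad|\nu_i-e_n|\le C\eps_0^{1/2}\le\tfrac1{10}\qquad\forall i\ge0 .
\]
Let $p,q\in\partial E\cap B_{1/8}$ be distinct, and choose $i$ with $\theta r_i/2\le|p-q|<r_i/2$. By Lemma \ref{lem:confine}, both points lie within $\delta r_i$ of $\partial H_i$. Therefore
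\begin{equation}\label{eq:cone}
|p_n-q_n|\le2\delta r_i+\tfrac1{10}|p-q|\le\tfrac15|p-q| .
\end{equation}

Lemma \ref{lem:confine} in $B_1$ shows that, inside $B_{1/2}$, the set $E$ contains $\{x_n<-2\delta\}$ and does not meet $\{x_n>2\delta\}$. So each vertical segment across $Z_{1/16}\subset B_{1/8}$ meets $\partial E$. By \eqref{eq:cone}, it does so exactly once, and $\partial E\cap Z_{1/16}$ is the graph of a $\frac14$-Lipschitz function $u$. The regions below and above the graph are connected, so $E$ is the subgraph of $u$ in $Z_{1/16}$.

Finally, Lemma \ref{lem:minimal}, after translation and dilation, shows that $E$ is a minimizer near each point of this graph. Theorem \ref{thm:FV} gives $u\in C^\infty$.
\end{proof}

\section{The singular set}\label{sec:singular}

Let $E$ be stationary in $\Omega$ and $p\in\partial E\cap\Omega$. A \emph{blow-up} of $E$ at $p$ is a limit of $(E-p)/r_j$ with $r_j\to0$. By Proposition \ref{prop:MSW}(a) and the compact embedding of $W^{2s}_1$ into $L^1$ on balls, every sequence $r_j\to0$ has a subsequence that gives a blow-up. By parts (b) and (c), each blow-up is a cone $\cC$ that is stationary in $\R^n$, with $0\in\partial\cC$.

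We shall use two elementary facts. First, if a cone is invariant under translations in a subspace $V$, then its blow-ups at $p\notin V$ are invariant under $V\oplus\R p$. Second, a cone that is invariant under a hyperplane and has nonempty boundary is a half-space.

\begin{Lemma}[persistence of regular points]\label{lem:persist}
A point at which some blow-up is a half-space is regular. Moreover, let $E_j\to E$ be as in Proposition \ref{prop:MSW}(b), and let $p$ be a regular point of $E$. Then there is $r>0$ such that, for large $j$, the set $\partial E_j\cap B_r(p)$ consists of regular points and has $\cH^d$-measure at most $Cr^d$.
\end{Lemma}
\begin{proof}
For integer valued functions, convergence in $H^s$ implies convergence in $W^{2s}_1$ on balls. Since $\chi_E(x)\chi_{E^c}(y)=(\chi_E(x)-\chi_E(y))_+$, the densities of $\mu_{E_j,\nu}$ converge in $L^1_{\rm loc}(B\times B)$ in the setting of Proposition \ref{prop:MSW}(b). Consequently,
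\begin{equation}\label{eq:cont}
\Ex(E_j,H;p_j,\rho)\to\Ex(E,H;p,\rho)\qquad\text{if }p_j\to p\text{ and }B_\rho(p)\Subset B .
\end{equation}
Suppose that a blow-up of $E$ at $p$ is a half-space, as is the case at regular points. Applying \eqref{eq:cont} to the rescalings of $E$, we find $H$ and arbitrarily small $\rho$ with $\Ex(E,H;p,\rho)<\eps_0$. By Theorem \ref{thm:eps}, $p$ is regular.

For the second claim, $L^1$ convergence provides points $p_j\in\partial E_j$ with $p_j\to p$. By \eqref{eq:cont}, Theorem \ref{thm:eps} applies to $E_j$ in $B_\rho(p_j)$ for large $j$. We take $r=\rho/32$.
\end{proof}

\begin{Theorem}[partial regularity]\label{thm:partial}
Let $d\ge1$, $s\in(0,1/2)$, and let $E$ be stationary in an open set $\Omega\subset\R^{d+1}$. Then $\Sing(E)$ has Hausdorff dimension at most $d-1$. If $d=1$, it has no accumulation points in $\Omega$.
\end{Theorem}
\begin{proof}
We follow \cite{Federer}. By Proposition \ref{prop:MSW}(b) and Lemma \ref{lem:persist}, along a blow-up sequence $E_j\to\cC$ limits of singular points are singular. Any open cover of $\Sing(\cC)\cap\overline B_1$ thus covers $\Sing(E_j)\cap\overline B_1$ for large $j$. For the Hausdorff content, this gives
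\begin{equation}\label{eq:usc}
\cH^t_\infty(\Sing(\cC)\cap\overline B_1)\ge\limsup_{j\to\infty}\cH^t_\infty(\Sing(E_j)\cap\overline B_1).
\end{equation}

Suppose $\cH^t(\Sing(E))>0$ for some $t>d-1$. At $\cH^t$-almost every $p\in\Sing(E)$ we have $\limsup_{r\to0}r^{-t}\cH^t_\infty(\Sing(E)\cap B_r(p))>0$; see \cite[\S3]{Simon}. By \eqref{eq:usc}, a suitable blow-up $\cC$ at such a point has $\cH^t(\Sing(\cC))>0$.

If $\cC$ is invariant under a subspace $V$ with $\dim V\le d-1$, then $\cH^t(V)=0$. We may therefore repeat the argument at a point outside $V$ and gain one direction of invariance. Starting from $V=\{0\}$, we reach a cone that is invariant under a hyperplane and has singular points. This is impossible.

Let $d=1$, and suppose that singular points $p_j\ne p$ converge to $p\in\Omega$. Blowing up with $r_j=|p_j-p|$ gives a cone with a singular point on the unit circle. This cone has a singular ray, which contradicts the dimension bound.
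\end{proof}

\begin{Remark}[sharpness]
The set $E=\{x_1x_2>0\}$ is singular along $S=\{x_1=x_2=0\}$, which has dimension $d-1$. Let us check that it is stationary in $\R^n$. The reflections in $\{x_1=0\}$ and $\{x_2=0\}$ exchange $E$ and $E^c$, so $\kappa_s[E]=0$ on $\partial E\setminus S$. By \eqref{eq:curvature}, $\delta P_s(E)[X]$ is unchanged if we multiply $X$ by a cutoff that equals one near $S$ and is supported within distance $\eps$ of $S$. The new field has gradient at most $C_X/\eps$. By \eqref{eq:variation},
\[
|\delta P_s(E)[X]|\le\frac{C_X}\eps\int_{\supp X\cap\{\dist(x,S)<\eps\}}\dist(x,\partial E)^{-2s}dx\le C_X\,\eps^{1-2s}\to0 .
\]
\end{Remark}

Smoothness away from a small set does not by itself prevent area from accumulating near that set. The next result excludes this.

\begin{Theorem}[area bound]\label{thm:area}
Let $E$ be stationary in $B_2$, with $P_s(E,B_2)\le\Lambda$. Then
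\[
\cH^d(\partial E\cap B_1)\le C(d,s,\Lambda).
\]
In particular, stationary sets have locally finite classical perimeter.
\end{Theorem}
\begin{proof}
By Proposition \ref{prop:MSW}(a), there is $\Lambda'=\Lambda'(d,s,\Lambda)$ such that
\begin{equation}\label{eq:growth}
P_s(E,B_\rho(x))\le\Lambda'\rho^{n-2s}
\end{equation}
for $x\in B_{3/2}$ and $\rho\le1/4$. Let $\mathcal A_R$ be the class of sets that are stationary in $B_R$ and satisfy \eqref{eq:growth} for all balls contained in $B_R$.

We claim that there is $R=R(d,s,\Lambda)\ge2$ for which every $A\in\mathcal A_R$ admits finitely many balls $B_{r_i}(x_i)$, with $x_i\in\overline B_1$, such that
\begin{equation}\label{eq:cover}
\sum_ir_i^d\le2^{-d},\qquad\cH^d\Big(\partial A\cap B_1\setminus\bigcup_iB_{r_i}(x_i)\Big)\le R .
\end{equation}
Otherwise, take counterexamples $A_j\in\mathcal A_j$. A subsequence converges to a set $A$ that is stationary in $\R^n$. By Theorem \ref{thm:partial}, the compact set $\Sing(A)\cap\overline B_1$ is covered by finitely many such balls with $\sum r_i^d\le2^{-d}$. Each point of the compact set $\overline B_1\setminus\bigcup_iB_{r_i}(x_i)$ is either regular for $A$ or outside $\partial A$. By Lemma \ref{lem:persist} or Proposition \ref{prop:MSW}(b), it has a neighborhood in which $\cH^d(\partial A_j)$ stays bounded as $j\to\infty$. So \eqref{eq:cover} holds for $A_j$ with $R=j$ large, a contradiction.

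Since $r_i\le1/2$ and $R\ge2$, each set $(A-x_i)/r_i$ again belongs to $\mathcal A_R$. We may thus iterate \eqref{eq:cover}. The balls of generation $l$ satisfy $\sum r^d\le2^{-dl}$. The parts of $\partial A$ discarded along the way have total measure at most $R\sum_{l\ge0}2^{-dl}\le2R$. The remainder is covered by the balls of every generation, so it is $\cH^d$-null. Hence $\cH^d(\partial A\cap B_1)\le2R$ for all $A\in\mathcal A_R$.

To finish, note that $4R(E-x)\in\mathcal A_R$ for $x\in B_1$, and cover $B_1$ by balls of radius $1/(4R)$.
\end{proof}

We close by linking stationarity with the viscosity theory.

\begin{Theorem}[viscosity property]\label{thm:visc}
Let $E$ be stationary in $\Omega$. Suppose that $p\in\partial E\cap\Omega$ lies on the boundary of a ball contained in $E$ or in $E^c$. Then $p$ is regular and $\kappa_s[E](p)=0$. In particular, $E$ solves $\kappa_s[E]=0$ in $\Omega$ in the viscosity sense of \cite{CRS}.
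\end{Theorem}
\begin{proof}
The set $E^c$ is stationary too. We may therefore assume that the blow-ups of $E$ at $p$ lie in a half-space whose boundary contains the origin. By Lemma \ref{lem:persist}, it suffices to prove the following: a stationary cone $\cC$ with $0\in\partial\cC$ and $\cC\subset\{x\cdot\nu_0<0\}$ is a half-space.

We use downward induction on the dimension of a subspace $V$ under which $\cC$ is invariant. The case $\dim V=d$ is clear, so let $\dim V<d$. Since $|\cC|>0$, we have $\nu_0\in V^\perp$. Let $K$ be the nonempty compact set of unit vectors of $V^\perp$ in the essential support of $\chi_\cC$. The unit sphere of $V^\perp$ is connected. On it, the continuous function $\nu\mapsto\max_{x\in K}x\cdot\nu$ is nonpositive at $\nu_0$ and equals one on $K$. Hence it vanishes at some $\nu$.

Then $\cC\subset H=\{x\cdot\nu<0\}$, and some $q\in K$ lies on $\partial H$, hence on $\partial\cC$. A blow-up of $\cC$ at $q$ is contained in $H$ and invariant under $V\oplus\R q$. By the induction hypothesis it is a half-space, so $q$ is regular. Therefore
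\[
0=\kappa_s[\cC](q)=2\int_{H\setminus\cC}k(q-y)\,dy,
\]
which forces $\cC=H$.
\end{proof}

\appendix

\section{Results from the literature}\label{app}

The first result collects consequences of the monotonicity formula and of the compactness theory of Millot, Sire and Wang \cite[Section 6]{MSW}, in the case of zero prescribed curvature.

\begin{Proposition}[monotonicity and compactness]\label{prop:MSW}
The following statements hold.
\begin{enumerate}
\item[(a)] If $E$ is stationary in $\Omega$, $B_r(x)\Subset\Omega$ and $0<\rho\le r$, then
\[
\rho^{2s-n}P_s(E,B_\rho(x))\le C\big(1+r^{2s-n}P_s(E,B_r(x))\big).
\]
\item[(b)] Let $E_j$ be stationary in a ball $B$, with $\sup_jP_s(E_j,B)<\infty$ and $E_j\to E$. Then $E$ is stationary in $B$, and $\chi_{E_j}\to\chi_E$ strongly in $H^s_{\rm loc}(B)$. If $x_j\in\partial E_j$ and $x_j\to x\in B$, then $x\in\partial E$.
\item[(c)] If $E$ is stationary in $\Omega$, $x\in\Omega$, $r_j\to0$ and $(E-x)/r_j\to\cC$, then $\cC$ is a cone with vertex at the origin.
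\end{enumerate}
\end{Proposition}

In \cite{MSW} these facts are expressed through the Caffarelli--Silvestre extension $W$ of $\chi_E-\chi_{E^c}$ to $\R^n\times(0,\infty)$. The quantity
\[
\Theta(r)=r^{2s-n}\int_{B_r^+(x,0)}t^{1-2s}|\nabla W(y,t)|^2\,dydt
\]
is nondecreasing in $r$. The usual trace and extension inequalities give $\rho^{2s-n}P_s(E,B_\rho(x))\le C(1+\Theta(4\rho))$ and $\Theta(r/2)\le C(1+r^{2s-n}P_s(E,B_r(x)))$. This yields (a) for $\rho\le r/8$, and the remaining range is trivial.

The second result is due to Figalli and Valdinoci \cite{FV}, building on \cite{BFV}.

\begin{Theorem}[Lipschitz minimizers are smooth]\label{thm:FV}
Let $E$ minimize $P_s(\cdot,B)$ among the sets that agree with it outside a ball $B$. If $\partial E\cap B$ is locally a Lipschitz graph, then it is of class $C^\infty$.
\end{Theorem}

The last result is the interior estimate for the fractional Laplacian with bounded right-hand side; see \cite[Chapters 1 and 2]{FR}.

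\begin{Proposition}[linear interior estimate]\label{prop:linear}
Let $U\in L^2(\R^d)$ vanish outside $D_2$. Assume that $\|U\|_{L^2}\le1$ and $|\int U\cL\zeta|\le\|\zeta\|_{L^1}$ for all $\zeta\in C_c^\infty(D_1)$. Then $\|U\|_{C^{1,s}(D_{1/2})}\le C$.
\end{Proposition}

Indeed, $\cL U=g$ in $D_1$ with $|g|\le1$. The convolution of $g\chi_{D_1}$ with the fundamental solution of $\cL$, a multiple of $|x'|^{1+2s-d}$, is locally $C^{1,s}$. Its difference with $U$ is $\cL$-harmonic in $D_1$. That difference is therefore smooth, with interior bounds in terms of its $L^1$-norm with weight $(1+|x'|)^{-d-1-2s}$.

\begin{thebibliography}{99}

\bibitem{Allard}
W.K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{BFV}
B.~Barrios, A.~Figalli, and E.~Valdinoci, \emph{Bootstrap regularity for integro-differential operators, and its application to nonlocal minimal surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{13} (2014), 609--639.

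\bibitem{BLN}
J.P. Borthagaray, W.~Li, and R.H. Nochetto, \emph{Finite element discretizations of nonlocal minimal graphs: convergence}, arXiv:1905.06395, 2019.

\bibitem{Cabre}
X.~Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. \textbf{199} (2020), 1979--1995.

\bibitem{CRS}
L.~Caffarelli, J.-M. Roquejoffre, and O.~Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. \textbf{63} (2010), 1111--1144.

\bibitem{CFS}
M.~Caselli, E.~Florit-Simon, and J.~Serra, \emph{Yau's conjecture for nonlocal minimal surfaces}, arXiv preprint, 2023.

\bibitem{CSV}
E.~Cinti, J.~Serra, and E.~Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. \textbf{112} (2019), 447--504.

\bibitem{DSV}
S.~Dipierro, J.~Serra, and E.~Valdinoci, \emph{Improvement of flatness for nonlocal phase transitions}, Amer. J. Math. \textbf{142} (2020), 1083--1160.

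\bibitem{Federer}
H.~Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. \textbf{76} (1970), 767--771.

\bibitem{FR}
X.~Fern\'andez-Real and X.~Ros-Oton, \emph{Integro-differential elliptic equations}, Progress in Mathematics, vol.~350, Birkh\"auser, 2024.

\bibitem{FFMMM}
A.~Figalli, N.~Fusco, F.~Maggi, V.~Millot, and M.~Morini, \emph{Isoperimetry and stability properties of balls with respect to nonlocal energies}, Comm. Math. Phys. \textbf{336} (2015), 441--507.

\bibitem{FV}
A.~Figalli and E.~Valdinoci, \emph{Regularity and Bernstein-type results for nonlocal minimal surfaces}, J. Reine Angew. Math. \textbf{729} (2017), 263--273.

\bibitem{HHL}
Q.~Han, R.~Hardt, and F.~Lin, \emph{Geometric measure of singular sets of elliptic equations}, Comm. Pure Appl. Math. \textbf{51} (1998), 1425--1443.

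\bibitem{KT}
M.~Kwa\'snicki and J.~Thompson, \emph{Volumetric density estimates for nonlocal minimal surfaces}, arXiv:2605.02176, 2026.

\bibitem{Lombardini}
L.~Lombardini, \emph{Minimization problems involving nonlocal functionals: nonlocal minimal surfaces and a free boundary problem}, Ph.D. thesis, Universit\`a degli Studi di Milano and Universit\'e de Picardie Jules Verne, 2018.

\bibitem{MSW}
V.~Millot, Y.~Sire, and K.~Wang, \emph{Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces}, Arch. Ration. Mech. Anal. \textbf{231} (2019), 1129--1216.

\bibitem{Moy}
J.~Moy, \emph{$C^{1,\alpha}$ regularity of hypersurfaces of bounded nonlocal mean curvature in Riemannian manifolds}, arXiv preprint, 2023.

\bibitem{Pagliari}
V.~Pagliari, \emph{Halfspaces minimise nonlocal perimeter: a proof via calibrations}, Ann. Mat. Pura Appl. \textbf{199} (2020), 1685--1696.

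\bibitem{SV}
O.~Savin and E.~Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. Partial Differential Equations \textbf{48} (2013), 33--39.

\bibitem{Simon}
L.~Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal., vol.~3, Australian National University, 1983.

\end{thebibliography}

\end{document}
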